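\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\Spec}{Spec}
\newcommand{\OO}{\mathcal O}\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\hat{\mathfrak g}}\newcommand{\Z}{\mathbb Z}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}\newcommand{\Zpbar}{\overline{\mathbb Z}_p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
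\newtheorem{construction}[lemma]{Construction}
\numberwithin{equation}{section}

\title{The Taylor--Wiles method for simple groups without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an automorphy lifting theorem for groups of any simple type which are compact at infinity, with no hypothesis on the residual image or on the prime $p$. The residual representation may be reducible, and $p$ may be $2$ or a bad prime. The theorem assumes the existence of Galois representations attached to automorphic forms, and solvable base change for the given form. It concludes automorphy over a solvable extension.

The main step is unconditional. Two congruent Galois representations with Zariski dense image, which are connected locally at every place, are joined by an irreducible Taylor--Wiles family after a solvable base change.
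\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whitmore \cite{Whi} developed the Taylor--Wiles method for an arbitrary dual group $\hat G$, extending \cite{BHKT}. He assumes that $p$ does not divide the order of the Weyl group and that the residual image is $\hat G$-adequate, or satisfies a close variant of this condition. Adequacy forces $\hat G$-irreducibility, and his example in $\mathrm{Spin}_{16}$ shows that it is strictly stronger even for large $p$. We show that for representations with Zariski dense image all of these assumptions, including irreducibility, can be removed.

\subsection{Main ideas and theorems}

Let $\hat G$ be a split simple adjoint group over $\Z$, with Lie algebra $\g$, and let $\GG=\Aut(\hat G)$. Let $p$ be any prime, and let $\OO$ be the ring of integers of a finite extension $E/\mathbb Q_p$, with uniformizer $\varpi$. A \emph{solvable tower} is a finite tower of cyclic extensions. A set of $p$-adic representations of the Galois group of a $p$-adic field is \emph{bounded} if its members become semistable over a single finite extension and have Hodge--Tate weights in a single interval.

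\begin{definition}\label{def:conn}
Let $F$ be a number field and let $\rho_1,\rho_2:G_F\to\GG(\OO)$ be continuous.
\begin{enumerate}
\item We say $\rho_i$ is \emph{dense} if the Zariski closure of its image in $\GG_E$ contains $\hat G_E$.
\item We say $\rho_1,\rho_2$ are \emph{connected at} a place $v$ if their restrictions to $G_{F_v}$ are specializations, at two $\OO$-points, of a continuous homomorphism $r_v:G_{F_v}\to\GG(C_v)$. Here $C_v$ is a complete Noetherian local flat $\OO$-algebra with $C_v[1/p]$ geometrically integral. If $v\mid p$, we also ask that the $\Zpbar$-specializations of $\ad r_v$ form a bounded set.
\end{enumerate}
\end{definition}

Condition (2) holds when the two restrictions lie on a common geometrically irreducible component of the local lifting ring (a potentially semistable one if $v\mid p$).

Now let $F$ be totally real. Let $G/F$ be a connected reductive group with $G(F\otimes\mathbb R)$ compact, whose derived group is simply connected with dual group $\hat G$. There is a natural map ${}^LG\to\GG$. Fix an isomorphism $\mathbb C\cong\Qpbar$. As in \cite[\S6]{Whi}, we take Galois representations with some local-global compatibility as an input. We need the following part of the standard conjectures (cf.\ \cite{BG}).

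\begin{hypothesis}\label{hyp}
For every totally real solvable tower $F'/F$ and every automorphic representation $\pi$ of $G(\mathbb A_{F'})$, there is a continuous $\rho_\pi:G_{F'}\to\GG(\Qpbar)$, lifting the Galois action on the Dynkin diagram, with the following properties.
\begin{enumerate}
\item If $v\nmid p$ and $\pi_v$ is unramified, then $\rho_\pi$ is unramified at $v$, and the semisimple part of Frobenius is $\hat G$-conjugate to the image of the Satake parameter.
\item Suppose $v\nmid p$, $G$ is split at $v$, and $\pi_v$ is a subquotient of the normalized induction of a tame character $\chi$ of a split maximal torus. Then on $W_{F'_v}$ the representation $\ad\rho_\pi$ has the same trace as the parameter of $\chi$ acting on $\g$.
\item If $v\mid p$, the representations $\ad\rho_\pi|_{G_{F'_v}}$ form a bounded set as $\pi$ varies with fixed $\pi_\infty$ and fixed level at $p$.
\end{enumerate}
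\end{hypothesis}

We say $\rho$ is \emph{automorphic over} $F'$ if $\rho|_{G_{F'}}$ is $\GG(\Qpbar)$-conjugate to some $\rho_\pi$.

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. Let $\rho_1,\rho_2:G_F\to\GG(\OO)$ be continuous and almost everywhere unramified, and suppose that:
\begin{enumerate}
\item $\rho_1\equiv\rho_2 \bmod\varpi$, and $\rho_1,\rho_2$ are connected at every place;
\item $\rho_1$ and $\rho_2$ are dense;
\item $\ad\rho_1$ is pure at every finite place;
\item $\rho_1$ is automorphic over every totally real solvable tower over $F$.
\end{enumerate}
Then $\rho_2$ is automorphic over some totally real solvable tower $F'/F$. Any given finite set of places can be made to split completely in $F'$.
\end{theorem}

Nothing is assumed about $p$ or about the image of $\bar\rho=\rho_1\bmod\varpi$. The proof rests on the following unconditional result, which holds over any number field. Its precise form is Theorem \ref{thm:family}.

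\begin{theorem}\label{thm:introfamily}
Let $\rho_1,\rho_2$ be continuous and almost everywhere unramified, and let them satisfy (1) and (2) above. Then there are a solvable tower $F'/F$, an integer $q$, and a complete Noetherian local domain $A$ with two points $y_1,y_2$, with the following property. For every large $k$ there is a representation $G_{F'}\to\GG(A/p^k)$ which specializes at $y_i$ to $\rho_i\bmod p^k$, follows the given local families at the bad places, and is otherwise ramified only at $q$ Taylor--Wiles places of level $k$.
\end{theorem}

Normally one chooses Taylor--Wiles places to kill a residual dual Selmer group, and this is where adequacy enters. We instead interpolate $\rho_1$ and $\rho_2$ freely, on the local Galois groups and on finitely many global elements. These elements determine a power $p^c$ which will annihilate the dual Selmer group of the family. The point is that $c$ does not depend on the base field. We may therefore pass to a solvable extension over which the free interpolation is an actual Galois representation modulo $p^{2c+2}$, and then improve the precision indefinitely by Newton's method.

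On the automorphic side we have no bound on the ranks of the Taylor--Wiles modules over the diamond operators. We replace the usual depth argument by the construction of a projector along the family. Its rank is constant, and it is non-zero at $\rho_1$.

\begin{remark}
Theorem \ref{thm:main} falls short of an unconditional result for exceptional groups. We do not prove Hypothesis \ref{hyp}. Condition (4) asks for automorphy together with solvable base change; see \cite{Lab} for cyclic base change on general groups under Steinberg assumptions. To conclude automorphy over $F$ itself one also needs cyclic descent. Finally, the theorem is of minimal type, and (2) is a large image condition in characteristic zero. It therefore does not contain the modularity theorems of \cite{Whi}.
\end{remark}

Residually reducible lifting theorems go back to Skinner--Wiles \cite{SW}, who also used solvable base change to improve the geometry of deformation spaces. They were developed in \cite{Th15,ANT,Pan}. In rank two, recent work of Thorne \cite{Th26} and Dotto--Thorne \cite{DT} deduces modularity from a sufficiently accurate modular approximation, in the spirit of \cite{Kha}. These works concern $\GL_n$. For other dual groups the closest results known to us are \cite{BHKT,Whi,PW}, which impose residual hypotheses.

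Several of our tools are borrowed. Choosing Taylor--Wiles places by means of a characteristic zero representation, and isolating oldforms by a discriminant, come from \cite{Pan,NT}; see also \cite{ACHTW}. Lifting from high precision with a fixed loss at each step is the mechanism of \cite{Elk} and of relative deformation theory \cite{FKP,NP}. Patching along an ultrafilter is from \cite{Sch}.

\subsection{Structure of the paper}

Section \ref{sec:setup} constructs the ring $A$. Section \ref{sec:def} constructs $F'$ and proves Theorem \ref{thm:introfamily}. Section \ref{sec:local} contains the Hecke algebra computations at Taylor--Wiles places. Section \ref{sec:patch} proves Theorem \ref{thm:main}.

\section{Setup for a family of representations}\label{sec:setup}

Let $\hat T\subset\hat G$ be a split maximal torus, with roots $\Phi$, Weyl group $W$ and character group $X=\Z\Phi$. Put $r=\dim\hat T$ and $N=\dim\hat G$. Let $\varepsilon$ be the $p$-adic cyclotomic character. A semisimple element of $\hat G(\Qpbar)$ is \emph{generic} if it is conjugate to some $t\in\hat T$ for which the values $\alpha(t)$, $\alpha\in\Phi\cup\{0\}$, are distinct. Such a $t$ has trivial stabilizer in $W$.

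A \emph{coefficient domain} is a complete Noetherian local $\OO$-flat domain with finite residue field. Its \emph{points} are its $\OO$-algebra maps to $\Zpbar$. In this section and the next, $F$ is any number field and $\rho_1,\rho_2$ are as in Theorem \ref{thm:introfamily}.

\subsection{Two lemmas}

\begin{lemma}\label{lem:shrink}
Let $B$ be a coefficient domain with points $x_1,x_2$, and let $a\in B$ be non-zero at both. There are a local map $B\to A$ of coefficient domains, points $y_i$ of $A$ above $x_i$, and an integer $c$, such that $p^c\in aA$ and $\fm_B^cA\subset pA$.
\end{lemma}

\begin{proof}
We may replace $B$ by its normalization. Its rigid generic fibre $Y$ is then normal and connected \cite[\S7.3]{dJ}, so $Y\setminus\{a=0\}$ is connected \cite[\S2]{Con}. Let $b_1,\dots,b_m$ generate $\fm_B$, and put
\[A_n=B[[s_0,\dots,s_m]]/(as_0-p^n,\ ps_1-b_1^n,\dots,ps_m-b_m^n).\]
Its generic fibre is $Y_n=\{|a|>|p|^n,\ |b_j|^n<|p|\}$. These sets form an increasing admissible cover of $Y\setminus\{a=0\}$. So for large $n$ the $x_i$ lie in one connected component of $Y_n$.

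The completions of $A_n[1/p]$ at maximal ideals are completed local rings of $Y_n$ \cite[7.1.9]{dJ}. Hence $A_n[1/p]$ is normal, and is a finite product of domains. Its idempotents are locally constant on $Y_n$, so both points factor through the same factor. Take $A$ to be the image of $A_n$ in that factor.
\end{proof}

\begin{lemma}\label{lem:elements}
\begin{enumerate}
\item There is $z\in G_F$ with $\rho_1(z)=\rho_2(z)=1$ and $\varepsilon(z)\ne1$.
\item There are $\gamma_1,\dots,\gamma_m\in\ker\varepsilon$ such that, for $i=1,2$, the $\rho_i(\gamma_j)$ are generic elements of $\hat G$ whose fixed spaces span $\g_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $E$-span of the $p$-adic Lie algebra of $\rho_i(G_F)$ is a non-zero ideal of $\g_E$, by density, so it is $\g_E$. The radical of that Lie algebra spans a solvable ideal, so it vanishes. The Lie algebra of $(\rho_1,\rho_2)(G_F)$ is thus a subdirect product of semisimple algebras, and is semisimple. Therefore $\varepsilon$ does not factor through $(\rho_1,\rho_2)$, which gives (1).

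Let $Z$ be the Zariski closure of $(\rho_1,\rho_2)(\ker\varepsilon)$. Since $\ker\varepsilon$ contains all commutators, $Z^\circ$ maps onto $\hat G$ under both projections. So some $\gamma\in\ker\varepsilon$ has both images generic. For each $i$, the fixed spaces of its $G_F$-conjugates span a non-zero $\hat G$-stable subspace, which must be $\g_E$.
\end{proof}

Fix such elements, and enlarge $E$ to contain the eigenvalues of every $\ad\rho_i(\gamma_j)$.

\subsection{The ring $A$}

Fix a finite set $\Sigma$ of places of $F$, containing the places above $p$ and $\infty$ and those where $\rho_1$ or $\rho_2$ ramifies.

\begin{construction}\label{con:A}
Let $B=(\widehat\bigotimes_{v\in\Sigma}C_v)[[u]]$. This is a coefficient domain by \cite[Lemma 3.3]{BLGHT}. Let $x_1,x_2:B\to\OO$ be given by the points of Definition \ref{def:conn}, together with $x_1(u)=0$ and $x_2(u)=\varpi$. Put $I=\ker x_1\cap\ker x_2$. Then $B/I=\OO\times_{\OO/\varpi}\OO$, so we obtain
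\[\rho_{12}=(\rho_1,\rho_2):G_F\to\GG(B/I),\]
and $r_v$ lifts $\rho_{12}|_{G_{F_v}}$.

Choose $g_j\in\hat G(B)$ lifting $\rho_{12}(\gamma_j)$. Write the characteristic polynomial of $\Ad g_j-1$ as $T^rP_j(T)$, and put
\[d_j=P_j(0),\qquad e_j=P_j(\Ad g_j-1)\in\End(\g_B).\]
Wherever $d_j\ne0$ in characteristic zero, $g_j$ is regular semisimple, and $e_j$ is $d_j$ times the projection onto the Cartan subalgebra fixed by $g_j$. By Lemma \ref{lem:elements} and prime avoidance, there is $b\in B$, non-zero at both $x_i$, with $b\g_B\subset\sum_je_j\g_B$.

Apply Lemma \ref{lem:shrink} to $a=b\prod_j d_j$, obtaining $A,y_1,y_2$. Replace $A$ by its normalization in a finite extension of its fraction field over which each $g_j$ is conjugate to some $t_j\in\hat T$, and extend the $y_i$. Eigenvalues are integral and $\Phi$ generates $X$, so $t_j\in\hat T(A)$. Moreover $y_i(t_j)\in\hat T(\OO)$ is conjugate to $\rho_i(\gamma_j)$ over $\Qpbar$.
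\end{construction}

Choose $c_0\ge1$ such that $a$ and $\varepsilon(z)-1$ divide $p^{c_0}$ in $A$. Put
\begin{equation}\label{eq:const}
c=3c_0,\qquad s=c+1,\qquad n_0=2c+2.
\end{equation}
These constants are fixed before any base change is made.

Let $J=\ker y_1\cap\ker y_2$ and $M=J\g_A$, and put $M_s=M/p^sM$. As $A/J$ is torsion-free, we have $J\cap p^nA=p^nJ$. The elements of $e_jM$ commute with one another and are fixed by $g_j$. The conjugation taking $g_j$ to $t_j$ takes $x\in e_jM$ to an element $x^\flat\in J\otimes\operatorname{Lie}\hat T$, because the eigenvalues of $\ad x$ lie in $A$ and vanish at both $y_i$.

\section{Deformation theory}\label{sec:def}

\subsection{Embedding problems over solvable towers}

Write $V^*$ for the Tate dual of a Galois module $V$. If $v$ splits completely in $F'$, we identify a decomposition group $G_{F'_w}$ above $v$ with $G_{F_v}$ by conjugation in $G_F$.

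\begin{proposition}\label{prop:embed}
Let $H$ be a compact $p$-adic Lie group and $P$ a finite normal $p$-subgroup. Let $\bar\varphi:G_F\to H/P$ be a continuous surjection, unramified outside $\Sigma$. For each $v\in\Sigma$ let $\varphi_v:G_{F_v}\to H$ be a lift of its restriction.

Then there are a solvable tower $F'/F$, completely split at $\Sigma$, and a surjective lift $\varphi:G_{F'}\to H$, unramified outside $\Sigma$, whose restriction at each place above $v\in\Sigma$ is $H$-conjugate to $\varphi_v$.
\end{proposition}

\begin{proof}
We first dispose of surjectivity. The Frattini quotient of $H$ is finite. By Chebotarev we can add places to $\Sigma$, with unramified local lifts, so that their Frobenius elements meet every conjugacy class of this quotient. A proper subgroup of a finite group misses some conjugacy class. So any solution will now be surjective.

We prove the remaining assertions without assuming that $\bar\varphi$ is surjective. By induction along a chief series of $H$ in $P$, we may assume that $P$ is elementary abelian.

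Let $L$ be the splitting field of $P^*$. Choose a cyclic extension $F_1/F$ of degree $p$, split at $\Sigma$ and not contained in $L$. We claim that:
\begin{equation}\label{eq:cores}
\text{a class in $H^1(F_1,P^*)$ which is locally trivial outside $\Sigma$ has corestriction zero.}
\end{equation}
Indeed, by Chebotarev such a class is inflated from $\Gal(LF_1/F_1)=\Gal(L/F)$. It is therefore the restriction of a class $\psi$ over $F$, and its corestriction is $p\psi=0$.

The obstruction in $H^2(F,P)$ to lifting $\bar\varphi$ is locally trivial everywhere. Poitou--Tate duality pairs the locally trivial classes in $H^2(P)$ and $H^1(P^*)$ perfectly, with restriction adjoint to corestriction. By \eqref{eq:cores}, a lift $\varphi$ exists over $F_1$.

At the places $w$ above $\Sigma$, it differs from the prescribed local lifts by classes $c_w\in H^1(F_{1,w},P)$. Choose $F_2/F_1$ in the same way as $F_1/F$. By \eqref{eq:cores}, the restriction of $(c_w)$ is orthogonal to every class in $H^1(F_2,P^*)$ which is locally trivial outside $\Sigma$. By Poitou--Tate duality it therefore comes from $H^1(F_2,P)$ \cite[\S9.2]{NSW}. Twisting $\varphi$ by this global class gives the required local behaviour.

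Finally, $\varphi$ ramifies at only finitely many places outside $\Sigma$, and inertia there has image in the finite group $P$. A solvable extension split at $\Sigma$ removes this ramification \cite[Lemma 4.1.2]{CHT}.
\end{proof}

Choose an open ideal $\mathfrak b\subset B$ with $\mathfrak bA\subset p^{n_0}A$. Let
\[H\subset\GG(B/(I\cap\mathfrak b))\times\Z_p^\times\]
be the full preimage of $(\rho_{12},\varepsilon)(G_F)$. Since $\GG$ is smooth, $H$ is an extension of that image by a finite $p$-group. Apply Proposition \ref{prop:embed} with the local lifts $(r_v,\varepsilon)$. We obtain $F'$ and
\[\varphi:G_{F'}\to\GG(B/(I\cap\mathfrak b))\]
such that $(\varphi,\varepsilon)$ has image $H$. The group $H$ contains the elements $(g_j,1)$ and the central element $(1,\varepsilon(z))$. Also $(I\cap\mathfrak b)A\subset p^{n_0}J$. We let $G_{F'}$ act on the profinite module $M_s$ through $\varphi$; this action has finite image.

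\subsection{Taylor--Wiles places}\label{sec:TW}

Let $S$ be any finite set of places of $F'$ containing those above $\Sigma$. Say that $\gamma\in G_{F',S}$ has \emph{type} $j$ if $(\varphi,\varepsilon)(\gamma)=(g_j,1)$.

\begin{lemma}\label{lem:cocycle}
Let $\psi$ be a cocycle of $G_{F',S}$ with values in $M_s^*$. Suppose that $\psi(\gamma)\circ e_j=0$ for all $j$ and all $\gamma$ of type $j$. Then $p^{2c_0}[\psi]=0$. If $\psi$ takes values in $(\ad\rho_1)_E^\vee(1)$ instead, the same assumption gives $[\psi]=0$.
\end{lemma}

\begin{proof}
Let $\kappa\in\ker(\varphi,\varepsilon)$ and let $\gamma$ have type $j$. Then $\kappa\gamma$ has type $j$, and $\psi(\kappa)=\psi(\kappa\gamma)-\psi(\gamma)$. So $\psi(\kappa)\circ e_j=0$ for every $j$, and hence $p^{c_0}\psi(\kappa)=0$. Thus $p^{c_0}\psi$ is inflated from $H$. The central element $(1,\varepsilon(z))$ acts on the coefficients by $\varepsilon(z)$ and acts trivially on cohomology. So $\varepsilon(z)-1$ kills $H^1(H,M_s^*)$. The second case is identical.
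\end{proof}

Let $L$ be the splitting field of $M_s$ and $\mu_{p^s}$ over $F'$. Let $L'$ be the maximal abelian extension of $L$ of exponent $p^s$ unramified outside $S$. This is a number field, and every cocycle $G_{F',S}\to M_s^*$ factors through $\Gal(L'/F')$. Choose elements $\theta_1,\dots,\theta_q$, of types $j(1),\dots,j(q)$, such that:
\begin{itemize}
\item[(a)] every element of type $j$ agrees on $L'$ with some $\theta_\nu$ of type $j$;
\item[(b)] for $V=(\ad\rho_1)_E^\vee(1)$, the evaluation map $H^1(G_{F',S},V)\to\bigoplus_\nu V/(\theta_\nu-1)V$ is injective.
\end{itemize}
Condition (b) can be met by Lemma \ref{lem:cocycle} and finite-dimensionality. Put $t^{(i)}=(y_i(t_{j(\nu)}))_\nu\in\hat T(\OO)^q$.

\begin{definition}[Taylor--Wiles sets]\label{def:TW}
For each $k\ge n_0$, choose by Chebotarev a set $Q_k=\{v_1,\dots,v_q\}$ of places outside $S$, with geometric Frobenius lifts $\phi_\nu$, such that
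\[(\varphi,\varepsilon)(\phi_\nu)\equiv(g_{j(\nu)},1)\bmod p^{k+s},\qquad \phi_\nu|_{L'}=\theta_\nu|_{L'},\]
and such that $\phi_\nu\to\theta_\nu$ in $G_{F',S}$ as $k\to\infty$. Let $\sigma_\nu\in I_{v_\nu}$ lift a topological generator of tame inertia.
\end{definition}

In particular $q_{v_\nu}\equiv1\bmod p^{k+s}$. The element $\bar\rho(\phi_\nu)$ need not be regular, or even semisimple.

Let $H^2_c(M_s)$ be the second cohomology of the mapping fibre of
\[C^\bullet(G_{F',S\cup Q_k},M_s)\to\bigoplus_{v\in S\cup Q_k}C^\bullet(F'_v,M_s).\]
Poitou--Tate duality identifies it with the Pontryagin dual of $H^1(G_{F',S\cup Q_k},M_s^*)$, in such a way that the boundary maps $H^1(F'_v,M_s)\to H^2_c(M_s)$ are dual to localization. See \cite[\S\S5.4, 5.7]{Nek} for finite modules, and pass to the limit.

The group $G_{F'_{v_\nu}}$ acts trivially on $e_{j(\nu)}M_s$. Put $\mathcal L_\nu=\Hom(G_{F'_{v_\nu}},e_{j(\nu)}M_s)$. Its elements are given by arbitrary values at $\phi_\nu$ and $\sigma_\nu$.

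\begin{proposition}\label{prop:kill}
The cokernel of $\bigoplus_\nu\mathcal L_\nu\to H^2_c(M_s)$ is killed by $p^c$.
\end{proposition}

\begin{proof}
Let $\psi$ be a cocycle orthogonal to the image. By local duality, $\psi(\gamma)\circ e_{j(\nu)}=0$ for all $\gamma\in G_{F'_{v_\nu}}$. If $\gamma$ lies in inertia, then $\psi(\gamma)$ is fixed by Frobenius, since $q_{v_\nu}\equiv1\bmod p^s$. Hence $\psi(\gamma)\circ e_{j(\nu)}=d_{j(\nu)}\psi(\gamma)$. It follows that $p^{c_0}\psi$ is a cocycle of $G_{F',S}$. By (a) it satisfies the assumption of Lemma \ref{lem:cocycle}. So $p^{3c_0}[\psi]=0$.
\end{proof}

\subsection{Lifting the family}

\begin{theorem}\label{thm:family}
For each $k\ge n_0$ there are a continuous homomorphism $\rho^{[k]}:G_{F',S\cup Q_k}\to\GG(A/p^k)$ and elements $t^{[k]},\tau^{[k]}\in\hat T(A)^q$ such that:
\begin{enumerate}
\item $y_i\circ\rho^{[k]}\equiv\rho_i\bmod p^k$ for $i=1,2$;
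\item at each place above $v\in\Sigma$, $\rho^{[k]}$ is the reduction of a $\GG(A)$-conjugate of $r_v$;
\item $y_i(t^{[k]})=t^{(i)}$, $y_i(\tau^{[k]})=1$, and $\tau^{[k]}\equiv1\bmod p$;
\item for all $\nu$ and all $a,b\in\Z$,
\[\tr\ad\rho^{[k]}(\phi_\nu^a\sigma_\nu^b)\equiv\tr\Ad\big((t^{[k]}_\nu)^a(\tau^{[k]}_\nu)^b\big)\bmod p^k.\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A_n=A/(p^nJ+p^{k+s}A)$. For $s\le n\le k$, division by $p^n$ identifies the kernel of $\GG(A_{n+s})\to\GG(A_n)$ with $M_s$.

For $w\in S$, fix a lift $r_w$ to $\GG(A)$ of $\varphi|_{G_{F'_w}}\bmod p^{n_0}J$. We take it to be a conjugate of $r_v$ if $w$ lies above $v\in\Sigma$, and unramified otherwise. For $w=v_\nu$ we use tame homomorphisms $r_w$ to $\GG(A/p^{k+s})$ of the form
\begin{equation}\label{eq:tame}
\phi_\nu\mapsto g_{j(\nu)}\exp(x_\nu),\qquad\sigma_\nu\mapsto\exp(x'_\nu),\qquad x_\nu,x'_\nu\in p^se_{j(\nu)}M.
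\end{equation}
These are well defined, because the two images commute and $q_{v_\nu}\equiv1\bmod p^{k+s}$.

We show by induction on $n$, for $n_0\le n\le k$, that there is a homomorphism $\rho:G_{F',S\cup Q_k}\to\GG(A_n)$ with two properties. First, it agrees with $\varphi$ over $A_s$. Second, for some choice in \eqref{eq:tame}, its restriction at each $w\in S\cup Q_k$ is the reduction of $h_wr_wh_w^{-1}$, where $h_w\in\hat G(A)$ is trivial modulo $p^s$. For $n=n_0$ we take $\rho=\varphi$, $h_w=1$ and $x_\nu=x'_\nu=0$.

Suppose we are given such data at level $n$. For $s\le m\le n$, let $o_m\in H^2_c(M_s)$ be the obstruction to lifting the reduction of $\rho$ over $A_m$ to $A_{m+s}$, with local restrictions $M_s$-conjugate to the $h_wr_wh_w^{-1}$. It is represented by the $2$-cocycle of a continuous set-theoretic lift, together with the $1$-cochains comparing that lift with the local ones.

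Take $m=n-c$, so that $m\ge s+1$ and $m+s=n+1$ by \eqref{eq:const}. Reduction maps the extension $\GG(A_{n+s})\to\GG(A_n)$ to the extension $\GG(A_{m+s})\to\GG(A_m)$, and induces multiplication by $p^c$ on the kernels. Hence
\[o_m=p^co_n.\]
By Proposition \ref{prop:kill}, $o_m$ is the boundary of an element of $\bigoplus_\nu\mathcal L_\nu$.

Now add elements of $p^me_{j(\nu)}M$ to $x_\nu$ and $x'_\nu$. This leaves $r_{v_\nu}$ unchanged over $A_m$. Since $\exp(p^mx)\equiv1+p^mx\bmod p^{2m-1}J$ for $x\in M$, it twists $r_{v_\nu}$ over $A_{m+s}$ by an arbitrary element of $\mathcal L_\nu$. The obstruction changes by the boundary of that element, so we can make it vanish. The resulting lift to $A_{n+1}$ completes the induction.

Let $\rho^{[k]}$ be the reduction modulo $p^k$ of the homomorphism at level $k$. Put $t^{[k]}_\nu=t_{j(\nu)}\exp(x_\nu^\flat)$ and $\tau_\nu^{[k]}=\exp(x_\nu'^{\,\flat})$. Every modification was trivial modulo $J$, so (1)--(4) hold.
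\end{proof}

\section{Local computations}\label{sec:local}

Write $\mathbf X=X^q$, $\mathbf W=W^q$ and $e_W=\sum_{w\in\mathbf W}w\in\OO[\mathbf X\rtimes\mathbf W]$.

\begin{lemma}\label{lem:hecke}
Let $t\in\hat T(\OO)^q$ have trivial stabilizer in $\mathbf W$. Let $\mathfrak n\subset\OO[\mathbf X]$ be the kernel of evaluation at $t$, and put $\mathfrak q=\mathfrak n\cap\OO[\mathbf X]^{\mathbf W}$.
\begin{enumerate}
\item There is $x\in\OO[\mathbf X]$ with $x(t)\ne0$, with $x(wt)=0$ for $w\ne1$, and with $\mathfrak nx\subset\mathfrak q\OO[\mathbf X]$.
\item The two-sided ideal generated by $e_W$ contains some $\delta\in\OO[\mathbf X]$ with $\delta(t)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit of $t$ is free, so $E[\mathbf X]/\mathfrak qE[\mathbf X]=\prod_{\mathbf W}E$. For (1), lift the idempotent supported at $t$ and multiply by a large power of $p$.

For (2), choose $\lambda\in\OO[\mathbf X]$ taking distinct values on the orbit of $t$. The operator $h\mapsto h\lambda-(w\lambda)h$ multiplies the coefficient of $w'$ in $h$ by $w'\lambda-w\lambda$. Applying these operators to $e_W$, for all $w\ne1$, leaves $\delta=\prod_{w\ne1}(\lambda-w\lambda)$.
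\end{proof}

Now let $G$ be as in the introduction, and suppose it is split at $v=v_\nu\in Q_k$, with split maximal torus $T$. The group $X$ is the coroot lattice of $G$. It is a direct summand of $X_*(T)$, because $G^{\rm der}$ is simply connected. A retraction onto $X$, together with the generator of $k(v)^\times$ corresponding to $\sigma_\nu$, gives a surjection from the Iwahori subgroup $\mathrm{Iw}_v$ onto $\Delta_v=X/p^kX$. Let $\mathrm{Iw}_{1,v}$ be its kernel. We use two standard facts; see \cite{Ber,BK,Vig}.
\begin{itemize}
\item[(L1)] The Bernstein operators, for the uniformizer corresponding to $\phi_\nu$, give an action of $\OO[X\times\Delta_v]$ on $\mathrm{Iw}_{1,v}$-invariants. It is compatible with the trace to level $\mathrm{Iw}_v$. An irreducible representation with non-zero invariants is a subquotient of a tame principal series. The $W$-invariant operators act on its invariants by their values at the inducing character.
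\item[(L2)] Since $q_v\equiv1\bmod p^k$, the Bernstein presentation identifies the Iwahori--Hecke algebra modulo $p^k$ with $(\OO/p^k)[X_*(T)\rtimes W]$. The characteristic function of $G(\OO_{F'_v})$ becomes $\sum_{w\in W}w$.
\end{itemize}

\section{Automorphy lifting}\label{sec:patch}

We now prove Theorem \ref{thm:main}. Include in $\Sigma$ the places which are required to split, and let $F'$ be as in Section \ref{sec:def}. It is totally real. \emph{We suppose that $\rho_2$ is not automorphic over $F'$.}

We will use the fact that $\Hom_{\hat G}(\wedge^2\g_E,\g_E)$ is spanned by the Lie bracket \cite{Kos}. It implies that if $\ad\rho_\pi$ and $\ad\rho_2$ have the same trace, then $\rho_\pi$ and $\rho_2$ are $\GG(\Qpbar)$-conjugate. Indeed, the two linear representations are then irreducible and isomorphic, and an isomorphism can be rescaled to preserve the bracket.

\subsection{Setup and notation}

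Choose $\pi$ over $F'$ with $\rho_\pi$ conjugate to $\rho_1$. After applying a pinned automorphism to all the data above, we may assume that they are $\hat G(\Qpbar)$-conjugate. Choose a level $K=\prod K_v$ with $\pi^K\ne0$, small enough that every conjugate of $K$ meets $G(F')$ trivially. Choose $S$ so that $K$ is hyperspecial outside $S$, and take the sets $Q_k$ for this $S$. The group $G$ is split at the places of $Q_k$, since $\rho_1(\phi_\nu)\in\hat G$. We may enlarge $\OO$, replacing $A$ by a finite extension.

For $U\subset K$ with $U_p=K_p$, let $\mathcal S(U)$ be the finite free $\OO$-module of algebraic modular forms of level $U$, with coefficients in a fixed lattice in the algebraic representation attached to $\pi_\infty$. Let $\pi_1,\dots,\pi_l$ be the automorphic representations contributing to $\mathcal S(K)$. By our supposition there are $\beta_i\in G_{F'}$ with
\[\kappa_i:=\tr\ad\rho_{\pi_i}(\beta_i)\ne\tr\ad\rho_2(\beta_i).\]

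Let $K_0(Q_k)$ and $K_1(Q_k)$ be obtained from $K$ by using $\mathrm{Iw}_v$ and $\mathrm{Iw}_{1,v}$ at $Q_k$. Put $\Lambda=\OO[[\mathbf X\otimes\Z_p]]$, the completion of $\hat T^q$ at the identity of its special fibre, and let $\fa$ be its augmentation ideal. Then $\mathcal S(K_1(Q_k))$ is free over the quotient $\Lambda_k=\OO[\mathbf X/p^k]$ of $\Lambda$, and the trace identifies its quotient by $\fa$ with $\mathcal S(K_0(Q_k))$.

Outside $S\cup Q_k$, consider the Hecke operators giving the coefficients of the characteristic polynomial of the Satake parameter on $\g$. They generate a reduced algebra, in which $\ad\bar\rho$ determines a maximal ideal. Let $\mathcal M_k$ be the localization of $\mathcal S(K_1(Q_k))$ at this ideal and at the maximal ideal of $\OO[\mathbf X]$ given by $t^{(1)}\bmod\varpi$. It is a finite free $\Lambda_k$-module. We do not assume that its rank is bounded in $k$.

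\subsection{Patching}

Fix a non-principal ultrafilter on the indices $k$. Limits, and the phrase ``almost all $k$'', refer to it.

Let $L_0/F'$ be the field cut out by $\bar\rho$. Let $G_k$ be the Galois group over $F'$ of the maximal pro-$p$ extension of $L_0$ unramified outside $S\cup Q_k$. By class field theory, the number of generators of $G_k$ is bounded independently of $k$. Both $\rho^{[k]}$ and the Galois representations of the forms in $\mathcal M_k$ factor through $G_k$.

Let $\Pi$ be the free profinite product of the groups $G_{F'_w}$ for $w\mid p$ and a free profinite group of large finite rank. It is topologically finitely generated. Choose surjections $\mathrm{pr}_k:\Pi\to G_k$ which are the natural maps on the $G_{F'_w}$, and which send certain fixed free generators to $\phi_\nu$, $\sigma_\nu$ and $\beta_i$. We denote those generators by the same letters. For almost all $k$, the representation $\bar\rho\circ\mathrm{pr}_k$ is independent of $k$.

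The determinant of $\ad\bar\rho\circ\mathrm{pr}_k$ has a Noetherian universal deformation ring \cite[\S3]{Che}. Fix a finite extension of each $F'_w$, $w\mid p$, and an interval of Hodge--Tate weights, which serve both for Hypothesis \ref{hyp}(3) and for the families $r_v$. Let $\mathcal Y$ be the set of continuous homomorphisms $\Pi\to\GG(\Qpbar)$ whose adjoint representation lifts this determinant and is bounded by these data on each $G_{F'_w}$. Let $R^\Pi$ be the quotient of the universal ring by the intersection of the kernels of the points given by $\mathcal Y$. It is reduced. Write $\mathrm t:\Pi\to R^\Pi$ for the universal trace, and put
\[R=R^\Pi\,\widehat\otimes\,\OO[\mathbf X]^\wedge\,\widehat\otimes\,\Lambda,\]
where $\OO[\mathbf X]$ is completed at $t^{(1)}\bmod\varpi$. The last two factors carry tautological points $t,\tau\in\hat T(R)^q$. Let $I_k\subset R$ be the ideal generated by the elements
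\begin{gather}
\mathrm t(\gamma\lambda)-\mathrm t(\gamma)\qquad(\gamma\in\Pi,\ \lambda\in\ker\mathrm{pr}_k),\label{eq:rel1}\\
\mathrm t(\phi_\nu^a\sigma_\nu^b)-\tr\Ad(t_\nu^a\tau_\nu^b)\qquad(a,b\in\Z).\label{eq:rel2}
\end{gather}
By Hypothesis \ref{hyp}(1) and Chebotarev, the determinants of the adjoint Galois representations of the forms in $\mathcal M_k$ glue to a determinant valued in the reduced Hecke algebra. By Hypothesis \ref{hyp}(3), this makes $\mathcal M_k$ an $R$-module. By Hypothesis \ref{hyp}(2) and (L1), we have $I_k\mathcal M_k=0$.

Let $I_\infty$ be the ideal of limits of sequences $f_k\in I_k$, and put $R_\infty=R/I_\infty$.

Since $\Pi$ is a free product, $\rho^{[k]}\circ\mathrm{pr}_k$ lifts to a homomorphism $\Pi\to\GG(A)$ which is conjugate to $r_v$ on each $G_{F'_w}$. All its specializations lie in $\mathcal Y$, and the points of $A$ separate its elements. Together with $t^{[k]}$ and $\tau^{[k]}$, this lift therefore defines $\xi_k:R\to A$, and $\xi_k(I_k)\subset p^kA$ by Theorem \ref{thm:family}. In the limit we get
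\[\xi:R_\infty\to A,\qquad \eta_i:=y_i\circ\xi:R_\infty\to\OO.\]
Here $\eta_i$ corresponds to the triple $(\lim_k\rho_i\circ\mathrm{pr}_k,\ t^{(i)},\ 1)$. In particular $\eta_i(\fa)=0$.

\begin{lemma}\label{lem:ends}
\begin{enumerate}
\item There is $f\in R$ with $\eta_2(f)\ne0$ and $f\mathcal M_k\subset(\fa,p^k)\mathcal M_k$ for almost all $k$.
\item There is a non-zero $u_0\in\OO$ with the following property. For each $n$ and almost all $k$, the module $\mathcal M_k/(\fa,p^n)$ has a vector $m$ and an $\OO/p^n$-valued functional $\ell$, on both of which $R$ acts by $\eta_1$, with $\ell(m)=u_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $\delta$ from Lemma \ref{lem:hecke} at $t^{(2)}$, and put $f=\delta\prod_i(\mathrm t(\beta_i)-\kappa_i)$. By (L2), the image of $\delta$ on $\mathcal S(K_0(Q_k))/p^k$ lies in the span of the Hecke translates at $Q_k$ of $\mathcal S(K)$. The product kills these translates.

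For (2), choose an eigenform $m_0\in\mathcal S(K)$ and an eigenfunctional $\ell_0$, with the Hecke eigenvalues of $\pi$ outside $S$, such that $\ell_0(m_0)\ne0$. This is possible by semisimplicity. Take $x$ from Lemma \ref{lem:hecke} at $t^{(1)}$. On $\mathcal S(K_0(Q_k))/p^n$ put
\[m=xm_0,\qquad\ell(m')=\ell_0(e_Wxm').\]
The Satake parameters of $\pi$ at $Q_k$ tend to the class of $t^{(1)}$. So for large $k$ the central elements in $\mathfrak q$ kill $m_0$ and $\ell_0$ modulo $p^n$, and hence $\mathfrak n$ kills $m$ and $\ell$. Since $\mathbf W$ fixes $m_0$ modulo $p^k$, we get
\[\ell(m)=\sum_w x(wt^{(1)})^2\,\ell_0(m_0)=x(t^{(1)})^2\,\ell_0(m_0).\]
Finally, $R^\Pi$ acts on $m$ and $\ell$ through $\rho_1\circ\mathrm{pr}_k$, which agrees with $\eta_1$ modulo $p^n$ for almost all $k$.
\end{proof}

\subsection{The tangent space at $\rho_1$}

Let $\mathcal T=\Der_\OO(R_\infty,E)$ be the space of continuous derivations at $\eta_1$. Let $\Pi$ act on $\g_\OO$ through $\lim_k\rho_1\circ\mathrm{pr}_k$, whose image is $\rho_1(G_{F'})$. Let $\mathcal K\subset\Pi$ be the group of limits of sequences $\lambda_k\in\ker\mathrm{pr}_k$. Let $\mathcal H\subset H^1(\Pi,\g_E)$ be the space of classes which vanish on $\mathcal K$ and lie in $H^1_g$ at each $w\mid p$.

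\begin{lemma}\label{lem:inject}
There is an injection $\mathcal T\hookrightarrow\mathcal H$.
\end{lemma}

\begin{proof}
Let $\hat R$ be the completion of $R^\Pi[1/p]$ at $\eta_1$. It is reduced, by excellence. The Cayley--Hamilton quotient of $R^\Pi[[\Pi]]$ is finite over $R^\Pi$ \cite[Proposition 3.6]{WE}. It is an Azumaya algebra over the open locus $U\subset\Spec R^\Pi[1/p]$ of absolutely irreducible points, and becomes $M_N(\hat R)$ over $\hat R$ \cite[\S2]{Che}. We thus have a representation $V$ of $\Pi$ over $\hat R$. A derivation gives a specialization $V_\epsilon$ over $E[\epsilon]$, and so a class $\omega\in H^1(\Pi,\End\g_E)$.

\emph{The class lies in $H^1(\Pi,\g_E)$.} The locus in $U$ where $\Hom_\Pi(\wedge^2V,V)\ne0$ is closed, as one checks \'etale locally. It contains the dense set of points coming from $\mathcal Y$, so it is all of $U$. Invariance under finitely many generators of $\Pi$ is a linear system over $\hat R$. Its maximal minors vanish, since $\hat R$ is reduced, and its kernel at the closed point is the line spanned by the bracket. Hence the bracket lifts to an invariant map $\wedge^2V\to V$. So $\omega$ dies under the map $\End\g_E\to\Hom(\wedge^2\g_E,\g_E)$ given by acting on the bracket. This is a map of semisimple $\Pi$-modules, and its kernel is $\Der(\g_E)=\g_E$. The claim follows.

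\emph{The class is de Rham.} Let $\mathcal C$ be the image of $R^\Pi[[\Pi]]$ in $\prod_{\mathcal Y}\End(\g_{\Qpbar})$. It is a quotient of the Cayley--Hamilton algebra, and is faithful over $R^\Pi$. Hence $\mathcal C\otimes\hat R=M_N(\hat R)$, and $\mathcal C$ maps onto a lattice in $M_N(E[\epsilon])$. Let $G_{F'_w}$ act on $\mathcal C$ by left multiplication. By compactness, each finite quotient of $\mathcal C$ is a subquotient of a lattice in a finite sum of adjoint representations from $\mathcal Y$. Liu's theorem \cite{Liu} says that a lattice whose finite quotients are all subquotients of semistable lattices, with weights in a fixed interval, is itself semistable. So $V_\epsilon$ is potentially semistable at $w$.

By \eqref{eq:rel1} and absolute irreducibility, $\mathcal K$ acts trivially on $V_\epsilon$. Thus $\omega\in\mathcal H$.

Finally, suppose $\omega=0$. Then the derivation vanishes on $R^\Pi$. Let $\dot t_\nu,\dot\tau_\nu$ be the logarithmic derivatives of $t_\nu,\tau_\nu$. Then \eqref{eq:rel2} gives
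\[\sum_{\alpha\in\Phi}\alpha(t^{(1)}_\nu)^a\big(a\,\alpha(\dot t_\nu)+b\,\alpha(\dot\tau_\nu)\big)=0\qquad(a,b\in\Z).\]
The root values are distinct, so $\dot t_\nu=\dot\tau_\nu=0$.
\end{proof}

\begin{lemma}\label{lem:dim}
We have $\dim\mathcal H\le rq$.
\end{lemma}

\begin{proof}
Normalize lengths so that $\OO/p^n$ has length $n$. Error terms below are independent of $n$ and $k$. Let $\mathrm{Sel}_{k,n}\subset H^1(G_{F',S\cup Q_k},\g_\OO/p^n)$ consist of the classes which, at each $w\mid p$, are reductions of integral classes lying rationally in $H^1_g$. We impose no other local condition.

An open subgroup of $\Pi$ containing $\mathcal K$ contains $\ker\mathrm{pr}_k$ for almost all $k$. Reducing a lattice of cocycles for $\mathcal H$ modulo $p^n$, we find that $\mathrm{Sel}_{k,n}$ has length at least $n\dim\mathcal H-O(1)$ for almost all $k$.

We bound this length above by the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT}. The global invariants have bounded length. The dual Selmer group consists of classes of $G_{F',S}$ which vanish at $Q_k$. For $k$ large in terms of $n$, it has bounded length, by condition (b) of Section \ref{sec:TW} and the convergence $\phi_\nu\to\theta_\nu$. Up to $O(1)$, the local terms are as follows.
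\begin{itemize}
\item A place of $Q_k$ contributes $nr$, since $\rho_1(\theta_\nu)$ is regular semisimple.
\item A finite place $w\nmid p$ of $S$ contributes $0$, since purity gives $H^0(F'_w,\g_E(1))=0$.
\item A place $w\mid p$ contributes at most $n[F'_w:\mathbb Q_p](N-r)/2$. Indeed, purity gives $H^1_g=H^1_f$, and at each embedding at most $(N-r)/2$ Hodge--Tate weights of $\ad\rho_1$ are non-zero of a given sign.
\item A real place contributes at most $-n(N-r)/2$, since an automorphism of $\g_E$ of order at most two has fixed space of dimension at least $(N-r)/2$.
\end{itemize}
As $F'$ is totally real, the total is at most $nrq+O(1)$.
\end{proof}

\begin{proposition}\label{prop:unram}
The restriction map $\mathcal T\to\Der_\OO(\Lambda,E)$ is an isomorphism.
\end{proposition}

\begin{proof}
The target has dimension $rq$. By the last two lemmas it suffices to prove surjectivity.

Let $\partial:\Lambda\to\OO$ be a derivation at the augmentation. For $k\ge n$ it defines a map $\Lambda_k\to(\OO/p^n)[\epsilon]$. Let $\mathcal N$ be the base change of $\mathcal M_k$ along this map, a free module. Take $m,\ell$ from Lemma \ref{lem:ends}, and lift $m$ to $\tilde m\in\mathcal N$. For $g\in R$, write
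\[(g-\eta_1(g))\tilde m=\epsilon D(g),\qquad D(g)\in\mathcal N/\epsilon\mathcal N.\]
Then $D(gg')=gD(g')+\eta_1(g')D(g)$. So $\ell\circ D$ is a derivation $R\to\OO/p^n$ at $\eta_1$. For almost all $k$ it kills $I_k$, and its restriction to $\Lambda$ is $u_0\partial$. There are only finitely many derivations $R\to\OO/p^n$ at $\eta_1$. Passing to the limit in $k$, and then in $n$, gives an element of $\mathcal T$ which restricts to $u_0\partial$.
\end{proof}

\subsection{Moving eigenvectors along the family}

Choose a presentation $\Lambda[[z_1,\dots,z_d]]\twoheadrightarrow R$, and pull back $I_k$, $I_\infty$ and $\xi$ to the power series ring. By Proposition \ref{prop:unram}, there are $f_1,\dots,f_d\in I_\infty$ such that
\[a'=\xi\big(\det(\partial f_i/\partial z_j)\big)\in A\]
is non-zero at $y_1$. Let $f$ be as in Lemma \ref{lem:ends}(1).

\begin{proposition}\label{prop:move}
If $y$ is a point of $A$ with $y(a')\ne0$, then $y\xi(f)\in y\xi(\fa)\Zpbar$.
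\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:shrink} to $A$, the points $y_1,y$ and the element $a'$. We obtain a domain $A'$, to which both points extend, and an integer $c'$ with $p^{c'}\in a'A'$ and $\fm_A^{c'}A'\subset pA'$. Put $h=c'd$. Fix a large $n$, and then take $k\ge n$ in a sufficiently small set of the ultrafilter.

Since $\xi(\tau)\equiv1\bmod p$, the map $\Lambda\to A'/p^n$ factors through $\Lambda_k$. The finite free $A'/p^n$-module
\[\mathcal N=\mathcal M_k\otimes_{\Lambda_k}A'/p^n\]
is a module over $\mathcal A=A'[[z_1,\dots,z_d]]/(I_k,p^n)$. Let $\mathfrak i\subset\mathcal A$ be the ideal generated by the elements $\zeta_j=z_j-\xi(z_j)$.

Each $f_i$ is a limit of elements of $I_k$. By our choice of $k$, the ideal $I_k$ therefore contains series whose values and first derivatives at $\xi$ agree with those of the $f_i$ modulo $p^nA'$. Taylor expansion and Cramer's rule give $a'\mathfrak i\subset\mathfrak i^2$. Write $p^{c'}\zeta_i=\sum_jb_{ij}\zeta_j$ with $b_{ij}\in\mathfrak i$, and put $e=\det(p^{c'}-(b_{ij}))$. Then
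\begin{equation}\label{eq:almost}
\mathfrak ie=0,\qquad e\equiv p^h\bmod\mathfrak i,\qquad e^2=p^he.
\end{equation}

Lift the action of $e$ on $\mathcal N$ to a matrix $\tilde e$ over $A'$. Put $\mu=p^{-h}\tilde e$, so that $\mu^2-\mu\equiv0\bmod p^{n-2h}$. The convergent expression
\[\mathbf e=\mu+\tfrac12(1-2\mu)\Big(1-\big(1+4(\mu^2-\mu)\big)^{-1/2}\Big)\]
is an idempotent matrix over $A'[1/p]$, and $p^h\mathbf e\equiv\tilde e\bmod p^{n-2h}$. None of these estimates involves the rank of $\mathcal N$.

Specialize first at $y_1$. Lemma \ref{lem:ends}(2) and \eqref{eq:almost} give $\ell(em)=p^hu_0$. This is non-zero modulo $p^{n-2h}$ when $n$ is large. So $\mathbf e\ne0$. As $A'$ is a domain of characteristic zero, the trace of $\mathbf e$ is a positive integer. Hence $y(\mathbf e)\ne0$.

Now specialize at $y$. Choose a primitive vector $m'$ over $\Zpbar$ fixed by $y(\mathbf e)$. Then $em'\equiv p^hm'\bmod p^{n-2h}$. Since $f-\xi(f)\in\mathfrak i$, equation \eqref{eq:almost} gives
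\[fm'\equiv y\xi(f)\,m'\bmod p^{n-3h}.\]
On the other hand $f\mathcal M_k\subset(\fa,p^k)\mathcal M_k$. Therefore $y\xi(f)\in(y\xi(\fa),p^{n-3h})\Zpbar$. The integer $h$ does not depend on $n$, and we let $n$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At $y_2$, the ideal $\xi(\fa)$ vanishes and $\xi(f)$ does not. So on some affinoid neighbourhood of $y_2$ in the generic fibre of $A$, the function $\xi(f)$ is strictly larger in absolute value than each of a finite set of generators of $\xi(\fa)$. By Proposition \ref{prop:move}, $a'$ vanishes at every point of this neighbourhood.

The completed local ring at $y_2$ is reduced, and the domain $A$ injects into it. Hence $a'=0$, which contradicts $y_1(a')\ne0$. So $\rho_2$ is automorphic over $F'$.
\end{proof}

\begin{thebibliography}{BLGHT}
\bibitem[ACHTW]{ACHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
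\bibitem[ANT]{ANT} P. Allen, J. Newton, J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).
\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[Ber]{Ber} J. Bernstein, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem[BHKT]{BHKT} G. B\"ockle, M. Harris, C. Khare, J. Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).
\bibitem[BK]{BK} C. Bushnell, P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).
\bibitem[BG]{BG} K. Buzzard, T. Gee, \emph{The conjectural connections between automorphic representations and Galois representations}, LMS Lecture Notes 414 (2014).
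\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Notes 414 (2014).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Con]{Con} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).
\bibitem[DDT]{DDT} H. Darmon, F. Diamond, R. Taylor, \emph{Fermat's last theorem}, in Elliptic curves, modular forms and Fermat's last theorem, Int. Press, 1997.
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[DT]{DT} A. Dotto, J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
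\bibitem[Elk]{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'ENS 6 (1973).
\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare, S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).
\bibitem[Kha]{Kha} C. Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003).
\bibitem[Kos]{Kos} B. Kostant, \emph{Eigenvalues of a Laplacian and commutative Lie subalgebras}, Topology 3 (1965).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).
\bibitem[Liu]{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
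\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[NP]{NP} S. Nikoloski, S. Patrikis, \emph{Lifting mod $p^n$ Galois representations}, arXiv:2610.23579.
\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[PW]{PW} H. Peng, D. Whitmore, \emph{An R=T theorem for certain orthogonal Shimura varieties}, arXiv:2602.04778.
\bibitem[Sch]{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem[SW]{SW} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Th15]{Th15} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
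\bibitem[Th26]{Th26} J. Thorne, \emph{Towards the Fontaine--Mazur conjecture for GL(2)}, arXiv:2608.07186.
\bibitem[Vig]{Vig} M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline{\mathbb F}_p$-representations}, Math. Ann. 331 (2005).
\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Whi]{Whi} D. Whitmore, \emph{The Taylor--Wiles method for reductive groups}, arXiv preprint, 2022.
\end{thebibliography}

\end{document}
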